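\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{a4wide}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}
\newcommand{\St}{\mathrm{St}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
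\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem{factrom}{Fact}
\renewcommand{\thefactrom}{\Roman{factrom}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Frobenius splittings for separably spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
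Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p>0$. We call a homogeneous space $G/H$ separably spherical if $\fg=\fb+\fh$ for some Borel subgroup $B$. In characteristic zero this is the usual notion of sphericity. For every odd $p$ we prove that all normal embeddings of such a space are Frobenius split, and that all their orbit closures are strongly $F$-regular, hence normal and Cohen--Macaulay. The kernels of the splittings are polynomials in matrix coefficients of the finite-dimensional representation $\bigwedge^n\fg$, $n=\dim G/H$, and no classification is used. Unless $p=3$ and $G$ has a factor of type $G_2$, a power of a single matrix coefficient gives a canonical splitting in the sense of Mathieu. Examples show that the Cohen--Macaulay property can fail for $p=2$, and that without separability both this property and the splitting can fail for every $p$, even if $H$ is reduced.

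As applications we obtain good filtrations on spaces of sections, and a local structure theorem in odd characteristic.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A basic problem about actions of a connected reductive group $G$ is to control the singularities of orbit closures and the cohomology of line bundles on them. The best answers are known for spherical varieties. A homogeneous space $G/H$ is \textit{spherical} if a Borel subgroup $B\subseteq G$ has an open orbit in it. An \textit{embedding} of $G/H$ is a normal $G$-variety which contains $G/H$ as a dense open orbit. Flag varieties, toric varieties and compactifications of symmetric spaces are examples.

\begin{factrom}[see \cite{Pop86,BI94}]\label{fact:Zero}
In characteristic zero, every orbit closure in an embedding $X$ of a spherical homogeneous space is normal and Cohen--Macaulay. If $X$ is projective, then globally generated line bundles on $X$ have no higher cohomology.
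\end{factrom}

The combinatorial description of embeddings is valid in all characteristics by the work of Knop~\cite{Kno91}, but the proofs of Fact~\ref{fact:Zero} are not. In characteristic $p>0$ the usual route to such statements is a \textit{Frobenius splitting}, i.e. an $\cO_X$-linear left inverse of $\cO_X\to F_*\cO_X$, as introduced by Mehta--Ramanathan~\cite{MR85}. The general result in this direction is due to Brion--Inamdar:

\begin{factrom}[see \cite{BI94}]\label{fact:BI}
Let $X$ be an embedding of a spherical homogeneous space in characteristic zero. Then for all but finitely many primes $p$ the reduction of $X$ modulo $p$ is Frobenius split, compatibly with all orbit closures.
\end{factrom}

The excluded primes depend on $X$, so Fact~\ref{fact:BI} says nothing about a given variety in a given characteristic. This leaves the following problem: \textit{Over a fixed field of characteristic $p$, are the embeddings of a spherical homogeneous space $G/H$ Frobenius split, and does Fact~\ref{fact:Zero} hold for them?} One has to take $H$ reduced, since Lauritzen~\cite{Lau93} found projective homogeneous spaces with non-reduced stabilizers which are not split. To our knowledge, the problem has so far been solved only for particular families, which are listed below.

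In this paper we show that the answer is negative in general, and that it is positive for all odd $p$ once sphericity is also required on the level of Lie algebras. The method comes from the work of Frahm~\cite{Fra17} on branching problems for real reductive groups. He constructs intertwining operators by writing their kernels as products of complex powers of matrix coefficients of finite-dimensional representations. His construction works because there are enough such matrix coefficients, and because they cut out the boundary of the open orbits. A Frobenius splitting is also an operator with a kernel, and we build this kernel in the same way, with integral exponents which add up to $p^e-1$.

\subsection*{Statement of the main results}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, and let $H\subseteq G$ be a closed reduced subgroup. We call the pair $(G,H)$ \textit{separably spherical} if
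$$ \fg=\fb+\fh $$
for some Borel subgroup $B$. The group $H$ need not be connected or reductive.

\begin{thmalph}[see Theorems~\ref{thm:Split} and \ref{thm:FRegular} and Corollary~\ref{cor:Vanishing}]\label{intro:A}
Assume that $p>2$ and that $(G,H)$ is separably spherical. Let $X$ be an embedding of $G/H$ and let $Y\subseteq X$ be a $G$-orbit closure, possibly $Y=X$.
\begin{enumerate}
\item $X$ is Frobenius split, compatibly with all closed $G$-stable subvarieties.
\item $Y$ is strongly $F$-regular. In particular, it is normal and Cohen--Macaulay.
\item If $X$ is projective, then $Y$ is globally $F$-regular. For every nef line bundle $\cL$ on $X$ we have $H^i(Y,\cL)=0$ for $i>0$, and $H^0(X,\cL)\to H^0(Y,\cL)$ is surjective.
\end{enumerate}
\end{thmalph}

The proof goes as follows. Put $n=\dim G/H$ and $q=p^e$. Operators $F^e_*\cO_X\to\cO_X$ correspond to kernels, which are sections of $\omega_X^{1-q}$. Every $\xi\in\bigwedge^n\fg$ defines a section $\tau_\xi$ of $\omega_X^{-1}$, and as a function on $G$ this section is a matrix coefficient of $\bigwedge^n\fg$. So every homogeneous polynomial of degree $q-1$ in the $\tau_\xi$ is a kernel on all embeddings simultaneously. The corresponding operator sends $1$ to a constant, and the task is to make this constant non-zero. We compute it by degenerating $\fh$ to a subalgebra whose stabilizer is a parabolic subgroup $P^-$ (see Theorem~\ref{thm:Limit}). It turns out to equal the constant which the same polynomial defines on the flag variety $G/P^-$ (see Theorem~\ref{thm:Trace}). For odd $p$ and large $q$ there are enough matrix coefficients to produce every kernel on $G/P^-$ (see Proposition~\ref{prop:Enough}), so the splittings of $G/P^-$ can be transferred to $X$.

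In almost all cases one matrix coefficient suffices, and it can be written down. Let $T\subseteq B$ be a maximal torus with Lie algebra $\ft$. For a positive root $\beta$ let $e_\beta,f_\beta$ be the Chevalley root vectors for $\pm\beta$, and let $d_\beta\in\{1,2,3\}$ be the squared length of $\beta$ relative to a short root of the same simple factor. Put
$$ R=\prod_{\beta>0}\big(1+d_\beta\,e_\beta\wedge f_\beta\big)\in{\textstyle\bigwedge}\fg. $$

\begin{thmalph}[see Theorem~\ref{thm:Canonical}]\label{intro:B}
Assume that $p>2$, that $G$ has no factor of type $G_2$ if $p=3$, and that $(G,H)$ is separably spherical. Then there is $\theta\in\bigwedge\ft$ with the following property. If $\xi$ is the component of degree $n$ of $R\wedge\theta$, then $\tau_\xi^{\,p-1}$ is the kernel of a $B$-canonical splitting of every embedding of $G/H$. This splitting is compatible with all closed $G$-stable subvarieties.
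\end{thmalph}

Neither of the two hypotheses of Theorem~\ref{intro:A} can be removed:

\begin{thmalph}[see Propositions~\ref{prop:Inseparable} and \ref{prop:Two}]\label{intro:C}\leavevmode
\begin{enumerate}
\item For every $p$ there is a connected reduced spherical subgroup $H$ of $G=\GL_3\times\GL_3$ and a smooth projective embedding of $G/H$ which is not Frobenius split. There is also a reduced spherical subgroup of $G\times\Gm$ whose homogeneous space has an embedding which is not Cohen--Macaulay.
\item For $p=2$ there is a separably spherical pair with an embedding which is not Cohen--Macaulay.
\end{enumerate}
\end{thmalph}

\subsection*{Applications}

A rational $G$-module has a \textit{good filtration} if it has an exhaustive ascending filtration whose factors are dual Weyl modules. By a theorem of Mathieu, canonical splittings produce such filtrations. This gives the modular form of the multiplicity free decomposition known in characteristic zero:

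\begin{coralph}[see Corollary~\ref{cor:Good}]
Under the hypotheses of Theorem~\ref{intro:B}, let $\cL$ be a $G$-linearized line bundle on an embedding $X$ of $G/H$. Then $H^0(X,\cL)$ has a good filtration in which each dual Weyl module occurs at most once. This applies in particular to $k[G/H]$.
\end{coralph}

The second application concerns the local structure theorem of Brion--Luna--Vust~\cite{BLV86}. For general varieties in positive characteristic it is only available up to a finite morphism (see \cite{Kno93}). Recall that a \textit{colour} of $X$ is a $B$-stable prime divisor which is not $G$-stable.

\begin{coralph}[see Theorem~\ref{thm:Local}]
Assume that $p>2$ and that $(G,H)$ is separably spherical. Then there is a parabolic subgroup $P\supseteq B$, with unipotent radical $U_P$, such that in every embedding of $G/H$ the complement of the colours is $U_PT$-equivariantly isomorphic to the product of $U_P$ and a normal toric variety.
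\end{coralph}

\subsection*{Relation to other work}

In a fixed characteristic, splittings were known for toric varieties and flag varieties (see \cite{MR85,BK05}), and for embeddings of a reductive group by Strickland~\cite{Str87} and Rittatore~\cite{Rit03}. De Concini--Springer~\cite{DS99} treated wonderful compactifications of symmetric spaces for $p\neq2$, and Tange~\cite{Tan12} treated a class of spaces which are parabolically induced from the group case. Theorem~\ref{intro:A} needs no structure of this kind, and no model in characteristic zero.

The strategy of lifting a splitting from a closed orbit is already used in \cite{Str87,BI94,DS99}. There it relies on a smooth compactification with normal crossing boundary and on a surjectivity statement for restriction of sections. Theorem~\ref{thm:Trace} and Proposition~\ref{prop:Enough} replace these two inputs. In characteristic zero the degeneration of $\fh$ inside the Grassmannian of $\fg$ was studied by Brion~\cite{Bri90}, following Demazure, and anticanonical sections given by products of vector fields appear in \cite{Bri97}. The element $R$ is the exponential of the standard $r$-matrix. Products of powers of the associated Poisson bivector with vector fields of $T$ are known from the Poisson geometry of flag varieties, in particular from the work of Lu and her collaborators (see e.g. \cite{LM17}). For the canonical splitting of $G/P^-$ itself see \cite{BK05,KLS14}. The vector bundle in Section~\ref{sec:Inseparable} is modelled on the examples of Lauritzen--Rao~\cite{LR97}.

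\subsection*{Outlook}

Two cases are not decided here. The example in characteristic two violates Theorem~\ref{intro:A}~(2), but we do not know whether Theorem~\ref{intro:A}~(1) alone holds for $p=2$. We also do not know whether a canonical splitting exists if $p=3$ and $G$ has a factor of type $G_2$. Theorem~\ref{intro:A} does hold in that case.

\subsection*{Structure of the paper}

Section~\ref{sec:Structure} describes the degeneration of $\fh$. In Section~\ref{sec:Kernels} we attach operators to polynomials in matrix coefficients and compare them with operators on a flag variety. Theorem~\ref{intro:A} is proved in Section~\ref{sec:Construction}, and the local structure theorem is deduced from the same construction in Section~\ref{sec:Local}. Section~\ref{sec:Canonical} treats canonical splittings, and Section~\ref{sec:Examples} contains the examples of Theorem~\ref{intro:C}.

\subsection*{Notation}

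Subgroups are closed and reduced, and Lie algebras are denoted by the corresponding gothic letters. For a vector space $V$ we write $V^\vee$ for its dual and $\PP(V)$ for the space of lines in $V$. The letter $q$ always denotes a power $p^e$ with $e\geq1$, and $F$ is the absolute Frobenius morphism. Sections of powers of $\omega_X$ on a normal variety $X$ are sections over the smooth locus.

\section{The structure of separably spherical pairs}\label{sec:Structure}

We show that in odd characteristic the Lie algebra $\fh$ degenerates to a subalgebra whose orbit in the Grassmannian is a flag variety with reduced stabilizer (see Theorem~\ref{thm:Limit}). This is the only place in the proof of Theorem~\ref{intro:A} where the parity of $p$ matters.

\subsection{Separably spherical pairs}

\begin{definition}
The pair $(G,H)$ is called \textit{separably spherical} if $\fg=\fb+\fh$ for some Borel subgroup $B\subseteq G$.
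\end{definition}

The condition says that the orbit map $B\to G/H$ is smooth, or equivalently that $H\to G/B$ is smooth. It implies that $BH$ is open in $G$.

\begin{example}
\begin{enumerate}
\item Let $p>2$ and let $H=G^\sigma$ for an involution $\sigma$. There is a parabolic subgroup $Q$ opposite to $\sigma(Q)$ such that the derived group of $Q\cap\sigma(Q)$ lies in $H$ (see \cite[Section 1]{DS99}). Take $B\subseteq Q$. For $y$ in the Lie algebra of the unipotent radical of $\sigma(Q)$ we have $y=(y+\sigma y)-\sigma y\in\fh+\fb$. Hence $(G,H)$ is separably spherical.
\item Let $p>2$ and let $(G_1,H)$ be $(\GL_{m+1},\GL_m)$ or $(\SO_{m+1},\SO_m)$. Choose Borel subgroups $T_1U_1\subseteq G_1$ and $T_HU_H\subseteq H$ defined by the same cocharacter of $H$. The weights of $T_H$ on $\Lie(U_1)/\Lie(U_H)$ form a basis of its character lattice. The cocharacter contracts $U_H\backslash U_1$ to the base point, so this variety is $T_H$-equivariantly isomorphic to its tangent space. Hence $T_HU_H$ has an open orbit with trivial scheme-theoretic stabilizer in the flag variety of $G_1$, and $(G_1\times H,\diag(H))$ is separably spherical.
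\item In characteristic zero every spherical pair satisfies $\fg=\fb+\fh$. This is the non-vanishing of a minor, so it persists modulo all large primes. Thus Theorem~\ref{intro:A} contains Fact~\ref{fact:BI}.
\end{enumerate}
\end{example}

From now until the end of Section~\ref{sec:Canonical} we assume $p>2$, and we fix a Borel subgroup $B=TU$ with $\fg=\fb+\fh$. Let $B^-=TU^-$ be the opposite Borel subgroup, and put $\fn=\Lie(U)$ and $\fn^-=\Lie(U^-)$. For a root $\beta>0$ let $e_\beta\in\fn$ and $f_\beta\in\fn^-$ come from a Chevalley basis, and put $h_\beta=[e_\beta,f_\beta]$. Then $[h_\beta,e_\beta]=2e_\beta$.

\subsection{The limit subalgebra}

Let $n=\dim G/H$. We embed the Grassmannian of subspaces of codimension $n$ in $\fg$ into $\PP(\bigwedge^n\fg^\vee)$ by sending a subspace to the top exterior power of its annihilator. Choose a cocharacter $\gamma:\Gm\to T$ which is positive on all positive roots and separates the weights of $\bigwedge^n\fg^\vee$. The morphism
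$$ t\mapsto\fh_t=\Ad(\gamma(t))\fh $$
from $\Gm$ to the Grassmannian extends to $\Aff^1$. Its value $\fh_0$ at $t=0$ is a subalgebra of $\fg$. It is spanned by the components of lowest $\gamma$-weight of the elements of $\fh$. Since $\fh\to\fg/\fb$ is surjective, and since $\fn$ is the sum of the positive $\gamma$-weight spaces, we have
\begin{equation}\label{eq:Limit}
 \fn^-\subseteq\fh_0 \qquad\mbox{and}\qquad \dim(\fh_0\cap\fn)=\dim(\fh\cap\fn).
\end{equation}

\begin{theorem}\label{thm:Limit}
The stabilizer of $\fh_0$ in $G$ is a parabolic subgroup $P^-\supseteq B^-$, and
$$ \fp^-=\fh_0+\ft=\{y\in\fg:[y,\fh_0]\subseteq\fh_0\}. $$
In particular, $gP^-\mapsto\Ad(g)\fh_0$ is a closed immersion of $G/P^-$ into $\PP(\bigwedge^n\fg^\vee)$.
\end{theorem}

We need two lemmas. Let $\eta$ span $\bigwedge^n\fh^\perp$, and let $\eta_0$ be its non-zero component of lowest $\gamma$-weight. Then $\eta_0$ is a $T$-eigenvector which spans $\bigwedge^n\fh_0^\perp$. Let $V\subseteq\bigwedge^n\fg^\vee$ be the linear span of $G\eta$.

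\begin{lemma}\label{lem:Lowest}
The lowest $\gamma$-weight space of $V$ is the line $k\eta_0$. This line is $B^-$-stable.
\end{lemma}

\begin{proof}
Since $V$ is $T$-stable, it contains $\eta_0$. The group $H$ preserves $k\eta$ and $BH$ is dense in $G$, so $V$ is spanned by $B\eta$. Each element of $B\eta$ is a multiple of $\eta_0$ plus terms of higher $\gamma$-weight. This proves the first claim. For $u\in U^-$ the vector $u\eta_0-\eta_0\in V$ only has components of lower $\gamma$-weight than $\eta_0$, so it is zero.
\end{proof}

\begin{lemma}\label{lem:Smooth}
We have $\dim(U\cap H)=\dim(\fn\cap\fh)$.
\end{lemma}

\begin{proof}
Since $B\to G/H$ is smooth, the scheme-theoretic intersection $B\cap H$ is smooth, with Lie algebra $\fb\cap\fh$. Its identity component is a semidirect product $T'\ltimes U'$ of a torus $T'$ and the identity component $U'$ of $U\cap H$. The torus $T'$ is $B$-conjugate to a subtorus of $T$, so $\Lie(T')\cap\fn=0$. Therefore $\fn\cap\fh=\Lie(U')$.
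\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Limit}]
By Lemma~\ref{lem:Lowest} the stabilizer $P^-$ contains $B^-$, so it is parabolic. The normalizer of $\fh_0$ in $\fg$ is $T$-stable and contains both $\fp^-$ and $\fh_0+\ft\supseteq\fb^-$. Suppose that it contains $e_\beta$. Since $f_\beta\in\fh_0$ by \eqref{eq:Limit}, we get
$$ -2e_\beta=[e_\beta,[e_\beta,f_\beta]]\in\fh_0. $$
As $p\neq2$, the normalizer is equal to $\fh_0+\ft$. In particular, $\fp^-\subseteq\fh_0+\ft$.

For $t\neq0$ the stabilizer of $\fh_t$ in $U$ contains $\gamma(t)(U\cap H)\gamma(t)^{-1}$. The dimension of stabilizers is upper semicontinuous. Together with Lemma~\ref{lem:Smooth} and \eqref{eq:Limit} this gives
$$ \dim(\fn\cap\fp^-)=\dim(U\cap P^-)\geq\dim(U\cap H)=\dim(\fn\cap\fh_0). $$
Hence $\fp^-=\fh_0+\ft$. The orbit map on $G/P^-$ is therefore proper, injective and injective on tangent spaces, so it is a closed immersion.
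\end{proof}

\subsection{A transversal subgroup}\label{sec:Transversal}

Let $P=LU_P\supseteq B$ be the parabolic subgroup opposite to $P^-$, with $L=P\cap P^-$. By Theorem~\ref{thm:Limit} the Lie algebra $\ft$ maps onto $\fp^-/\fh_0$. Write $T$ as a product of copies of $\Gm$. Then the product $A=\Gm^{\,r}$ of suitable factors satisfies $\fa\oplus\fh_0=\fp^-$. The group $S=U_PA$ has dimension $n$, and
\begin{equation}\label{eq:Transversal}
 \fg=\fs\oplus\fh_0.
\end{equation}
Let $\upsilon_U$ span the top exterior power of $\fu_P$. Let $\upsilon_A\in\bigwedge^r\fa$ correspond to the invariant polyvector field
$$ \delta_A=z_1\partial_{z_1}\wedge\cdots\wedge z_r\partial_{z_r}. $$
We put
$$ \xi_0=\upsilon_U\wedge\upsilon_A\in{\textstyle\bigwedge^n}\fs, $$
and we scale $\eta$ so that $\langle\eta_0,\xi_0\rangle=1$. If $\chi$ denotes the sum of the roots of $U_P$, then $\upsilon_U$ and $\xi_0$ have weight $\chi$, and $\eta_0$ has weight $-\chi$.

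\section{Matrix coefficients and kernels}\label{sec:Kernels}

A polynomial in the matrix coefficients of $\bigwedge^n\fg$ defines one kernel on the embeddings of $G/H$ and another one on $G/P^-$. We show that the two operators take the same value at $1$ (see Theorem~\ref{thm:Trace}), and that for large $q$ every kernel on $G/P^-$ arises in this way (see Proposition~\ref{prop:Enough}).

\subsection{Operators and their kernels}

For a variety $X$ put $\End_q(X)=\Hom_{\cO_X}(F^e_*\cO_X,\cO_X)$. Its elements are the additive maps $\varphi:\cO_X\to\cO_X$ with $\varphi(f^qg)=f\varphi(g)$. They extend uniquely to rational functions. We call $\varphi$ a \textit{splitting} if $\varphi(1)=1$, and \textit{compatible} with a closed subvariety $Y$ if $\varphi(\cI_Y)\subseteq\cI_Y$. A Frobenius splitting is a splitting in $\End_p(X)$. If $\varphi\in\End_q(X)$ is a splitting compatible with $Y$, then $g\mapsto\varphi(g^{q/p})$ is a Frobenius splitting compatible with $Y$.

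The following description is duality for the finite morphism $F^e$. See \cite[Section 1.3]{BK05} for $e=1$. The general case is obtained by iterating the trace map.

\begin{fact}\label{fact:Kernel}
Let $X$ be normal of dimension $n$. There is a natural bijection
$$ H^0(X,\omega_X^{1-q})\to\End_q(X),\qquad K\mapsto\varphi_K. $$
If $K=f\cdot(\partial_1\wedge\cdots\wedge\partial_n)^{q-1}$ in \'etale coordinates $x_1,\ldots,x_n$ on an open set, then
\begin{equation}\label{eq:Kernel}
 \varphi_K(g)^q=\partial_1^{(q-1)}\cdots\partial_n^{(q-1)}(fg),
\end{equation}
where $\partial_i^{(j)}$ denotes the $j$-th divided power of $\partial_i$.
\end{fact}

We call $K$ the \textit{kernel} of $\varphi_K$. Formula \eqref{eq:Kernel} has the following consequences.
\begin{enumerate}
\item[(K1)] The formation of $\varphi_K(1)$ commutes with \'etale pullback.
\item[(K2)] The $m$-th iterate of $\varphi_K$ has the kernel $K^{1+q+\cdots+q^{m-1}}$.
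\item[(K3)] Let $E$ be a prime divisor and $g$ a rational function. If $gK$ has no pole along $E$, then $\varphi_K(g)$ has no pole along $E$. If $gK$ vanishes to order at least $q$ along $E$, then $\varphi_K(g)$ vanishes along $E$.
\end{enumerate}
For an effective Cartier divisor $D$, the same duality identifies $\Hom(F^e_*\cO_X(D),\cO_X)$ with the space of kernels $K$ with $\Div K\geq D$.

\subsection{Matrix coefficients}

Let $X$ be an embedding of $G/H$. The Lie algebra $\fg$ acts on $X$ by vector fields. Taking exterior products, we obtain a $G$-equivariant linear map
$$ {\textstyle\bigwedge^n}\fg\to H^0(X,\omega_X^{-1}),\qquad\xi\mapsto\tau_\xi. $$
Let $\upsilon\in\bigwedge^n(\fg/\fh)$ be dual to $\eta$. On the open orbit, $\tau_\xi$ is given by a matrix coefficient:
\begin{equation}\label{eq:Tau}
 \tau_\xi(gH)=\langle g\eta,\xi\rangle\,g_*\upsilon.
\end{equation}
We extend $\xi\mapsto\tau_\xi$ multiplicatively to the symmetric algebra of $\bigwedge^n\fg$. Thus each homogeneous polynomial $\Phi$ of degree $m$ on $\bigwedge^n\fg^\vee$ gives a section $K_\Phi\in H^0(X,\omega_X^{-m})$. For $m=q-1$ we write $\varphi_\Phi$ for the operator with kernel $K_\Phi$. As an operator on the function field it does not depend on $X$.

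\begin{lemma}\label{lem:Vanishing}
Let $X$ be an embedding of $G/H$ and let $\Phi$ be homogeneous of degree $m$.
\begin{enumerate}
\item $K_\Phi$ vanishes to order at least $m$ along every $G$-stable prime divisor.
\item $\tau_{\xi_0}$ vanishes along every $B$-stable prime divisor.
\item If $m=q-1$, then $\varphi_\Phi$ is compatible with every closed $G$-stable subvariety of $X$, and $\varphi_\Phi(1)$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
At a general point of a $G$-stable prime divisor, all vector fields from $\fg$ lie in the tangent space of the divisor, which has dimension $n-1$. So every $\tau_\xi$ vanishes there, and (1) follows. The same argument proves (2), because $\xi_0\in\bigwedge^n\fb$.

For (3) it suffices to consider an irreducible closed $G$-stable subvariety $Y\neq X$. Let $\pi:\widetilde X\to X$ be the normalization of the blow-up of $Y$. It is again an embedding of $G/H$. The preimage of $Y$ has pure codimension one, so it has a component $E$ which is a $G$-stable prime divisor with $\pi(E)=Y$. Since $X$ is normal,
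\begin{equation}\label{eq:Push}
 \pi_*\cO_{\widetilde X}=\cO_X \qquad\mbox{and}\qquad \pi_*\cI_E=\cI_Y.
\end{equation}
By (1) and (K3) the operator $\varphi_\Phi$ preserves $\cI_E$. Hence it preserves $\cI_Y$.

Finally, $G/H$ has a projective embedding by Chevalley's theorem and normalization. The function $\varphi_\Phi(1)$ is regular on it and therefore constant.
\end{proof}

\subsection{Comparison with the flag variety}

We regard $\upsilon_U$ as a generator of the top exterior power of $\fg/\fp^-$. The group $P^-$ acts on $\upsilon_U$ and on $\eta_0$ by characters. They are inverse to each other on $T$, and hence on $P^-$. In analogy with \eqref{eq:Tau} we can therefore define
$$ \overline\tau_\xi\in H^0(G/P^-,\omega^{-1}),\qquad\overline\tau_\xi(gP^-)=\langle g\eta_0,\xi\rangle\,g_*\upsilon_U. $$
As before this gives sections $\overline K_\Phi$ and, for $\deg\Phi=q-1$, operators $\overline\varphi_\Phi\in\End_q(G/P^-)$. The function $\overline\varphi_\Phi(1)$ is constant, since $G/P^-$ is projective. Note that $\overline\tau_{\xi_0}\neq0$.

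\begin{proposition}\label{prop:Enough}
For $m$ sufficiently large, every element of $H^0(G/P^-,\omega^{-m})$ is of the form $\overline K_\Phi$.
\end{proposition}

\begin{proof}
By construction, the closed immersion of Theorem~\ref{thm:Limit} pulls $\cO(1)$ back to $\omega^{-1}$, and it pulls $\Phi\in H^0(\cO(m))$ back to $\overline K_\Phi$. Restriction of sections of $\cO(m)$ to a closed subvariety of projective space is surjective for large $m$ by Serre's vanishing theorem.
\end{proof}

\begin{theorem}\label{thm:Trace}
For every $\Phi$ of degree $q-1$ we have
$$ \varphi_\Phi(1)=\overline\varphi_\Phi(1). $$
\end{theorem}

\begin{proof}
We pull both kernels back to the group $S$, where they belong to one algebraic family.

By \eqref{eq:Transversal} the set $C=\{t\in\Aff^1:\fg=\fs\oplus\fh_t\}$ is an open neighbourhood of $0$. For $t\in C$ let $\eta_t\in\bigwedge^n\fh_t^\perp$ be normalized by $\langle\eta_t,\xi_0\rangle=1$. This vector depends regularly on $t$, and for $t=0$ it is the vector $\eta_0$ defined above. Let $\delta$ be the left-invariant $n$-vector field on $S$ with value $\xi_0$ at the identity. We define kernels on $S$ by
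$$ K_t(s)=\Phi(s\eta_t)\,\delta(s)^{q-1},\qquad s\in S,\ t\in C. $$
The variety $S\simeq\Aff^{n-r}\times\Gm^{\,r}$ has global coordinates. So \eqref{eq:Kernel} shows that
$$ c(t,s)=\big(\varphi_{K_t}(1)(s)\big)^q $$
is a regular function on $C\times S$.

Let $t\neq0$. The stabilizer of $\gamma(t)H$ has Lie algebra $\fh_t$. Hence the $S$-equivariant map
$$ S\to G/H,\qquad s\mapsto s\gamma(t)H, $$
is \'etale. It pulls $\tau_\xi$ back to $\langle s\eta_t,\xi\rangle\,\delta$. Indeed, this is clear at $s=1$, and it follows everywhere by equivariance. So the map pulls $K_\Phi$ back to $K_t$, and (K1) gives $c(t,s)=\varphi_\Phi(1)^q$. By continuity this identity also holds for $t=0$.

It remains to compute $K_0$. Write $s=ua$ with $u\in U_P$ and $a\in A$. Let $\delta_U$ be the left-invariant polyvector field on $U_P$ with value $\upsilon_U$ at the identity. Then
$$ \delta(ua)=\chi(a)\,\delta_U(u)\wedge\delta_A(a) \qquad\mbox{and}\qquad a\eta_0=\chi(a)^{-1}\eta_0. $$
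The two characters cancel, and we obtain
$$ K_0(ua)=\Phi(u\eta_0)\,\delta_U(u)^{q-1}\otimes\delta_A(a)^{q-1}. $$
The first factor is the restriction of $\overline K_\Phi$ to the open cell $U_P\subseteq G/P^-$. The second factor is the kernel of a splitting of $A$, because $\partial_z^{(q-1)}z^{q-1}=1$. Now \eqref{eq:Kernel} gives $c(0,s)=\overline\varphi_\Phi(1)^q$, and the theorem follows.
\end{proof}

\section{$F$-regularity -- Construction of splittings}\label{sec:Construction}

In this section we prove Theorem~\ref{intro:A}. We choose a polynomial $\Phi$ which is divisible by $\xi_0$, so that its kernel vanishes on the whole boundary of the open $B$-orbit.

\subsection{Globally $F$-regular varieties}

A domain $A$ essentially of finite type over $k$ is \textit{strongly $F$-regular} if for every $0\neq f\in A$ there are $e\geq1$ and an $A$-linear map $F^e_*A\to A$ which sends $f$ to $1$. Such rings are normal and Cohen--Macaulay, and regular rings are strongly $F$-regular (see \cite{HH89}). A variety is strongly $F$-regular if its local rings are. A projective variety is \textit{globally $F$-regular} if the section ring of some ample line bundle is strongly $F$-regular.

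Let $D$ be an effective Cartier divisor on a variety $Y$. We say that $Y$ is \textit{stably split along $D$} if for some $e$ there is an $\cO_Y$-linear map $F^e_*\cO_Y(D)\to\cO_Y$ with $1\mapsto1$.

\begin{fact}[{see \cite[Theorem 3.10 and Corollary 4.3]{Smi00}, \cite{LRT06}}]\label{fact:Smith}
For an irreducible projective variety $Y$ the following are equivalent:
\begin{enumerate}
\item $Y$ is globally $F$-regular.
\item $Y$ is stably split along every effective Cartier divisor.
\item $Y$ is stably split along some ample effective Cartier divisor whose complement is strongly $F$-regular.
\end{enumerate}
In this case $Y$ is strongly $F$-regular, and nef line bundles on $Y$ have no higher cohomology. Flag varieties $G/Q$, with $Q$ a reduced parabolic subgroup, are globally $F$-regular.
\end{fact}

\subsection{The splitting}

\begin{theorem}\label{thm:Split}
There exist $q$ and a homogeneous polynomial $\Psi$ of degree $q-2$ such that
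$$ K=\tau_{\xi_0}K_\Psi $$
is the kernel of a splitting of every embedding $X$ of $G/H$. This splitting is compatible with all closed $G$-stable subvarieties of $X$.
\end{theorem}

\begin{proof}
By Fact~\ref{fact:Smith} the flag variety $G/P^-$ is stably split along the divisor of $\overline\tau_{\xi_0}$. So it has a splitting with kernel $\overline\tau_{\xi_0}\psi$, where $\psi\in H^0(G/P^-,\omega^{2-q})$. By (K2) the iterates of this splitting have kernels of the same form, so we may take $q$ as large as we like. Proposition~\ref{prop:Enough} then gives $\psi=\overline K_\Psi$ for some $\Psi$. Put $\Phi=\xi_0\Psi$. By Theorem~\ref{thm:Trace} we have $\varphi_\Phi(1)=\overline\varphi_\Phi(1)=1$. The compatibility is Lemma~\ref{lem:Vanishing}~(3).
\end{proof}

\subsection{Singularities of orbit closures}

We use three standard results, all of which hold in any characteristic.

\begin{fact}\label{fact:Standard}
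\begin{enumerate}
\item An embedding of a spherical homogeneous space has finitely many $B$-orbits (see \cite{Kno95}).
\item Let a connected reductive group act on an affine variety $Z$, and let $Z'\subseteq Z$ be closed and stable. Every eigenvector of a Borel subgroup in $k[Z']$ has a power which extends to an eigenvector in $k[Z]$ (see \cite{Kno91}).
\item A normal $G$-variety is covered by $G$-stable open subsets which admit an equivariant immersion into the projective space of a $G$-module (see \cite{Sum74}).
\end{enumerate}
\end{fact}

\begin{theorem}\label{thm:FRegular}
Let $X$ be an embedding of $G/H$ and let $Y\subseteq X$ be a $G$-orbit closure. Then $Y$ is strongly $F$-regular. If $X$ is projective, then $Y$ is globally $F$-regular.
\end{theorem}

\begin{proof}Taking normalized closures in Fact~\ref{fact:Standard}~(3), we see that $X$ is covered by $G$-stable open subsets of projective embeddings. Strong $F$-regularity is a local property. So we may assume that $X$ is projective. Let $\cM$ be a very ample $G$-linearized line bundle on $X$.

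By Fact~\ref{fact:Standard}~(1) the variety $Y$ has a dense $B$-orbit $Y^\circ$. The elements of positive degree in the homogeneous coordinate ring of $Y$ which vanish on $Y\setminus Y^\circ$ form a non-zero $B$-stable ideal. This ideal contains a homogeneous $B$-eigenvector. Apply Fact~\ref{fact:Standard}~(2) to the action of $G\times\Gm$ on the cone over $X$. It shows that a power of this eigenvector extends to a $B$-eigensection of a power of $\cM$ on $X$. The divisor $D$ of this section is ample, effective and $B$-stable, and
$$ Y\setminus D=Y^\circ $$
is smooth. By Fact~\ref{fact:Smith} it suffices to prove that $Y$ is stably split along $D|_Y$.

Suppose first that $Y\neq X$, and take $\pi:\widetilde X\to X$ and $E$ as in \eqref{eq:Push}. The components of $\pi^*D$ are $B$-stable, and $E$ is not one of them, because $Y\not\subseteq D$. Consider on $\widetilde X$ the kernel $K$ of Theorem~\ref{thm:Split}. By Lemma~\ref{lem:Vanishing} it vanishes along each component of $\pi^*D$, and to order at least $q-1$ along $E$. Replace the splitting by a sufficiently high iterate, and $q$ by the corresponding power. Then (K2) gives
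$$ \Div K\geq\pi^*D+(q-1)E. $$
By (K3) the splitting $\varphi_K$ maps $\cO_{\widetilde X}(\pi^*D)$ to $\cO_{\widetilde X}$ and $\cI_E(\pi^*D)$ to $\cI_E$. Using \eqref{eq:Push} and the projection formula, we obtain
\begin{equation}\label{eq:DSplit}
 \varphi_K\big(\cO_X(D)\big)\subseteq\cO_X \qquad\mbox{and}\qquad \varphi_K\big(\cI_Y(D)\big)\subseteq\cI_Y.
\end{equation}
So $\varphi_K$ induces a map $F^e_*\cO_Y(D|_Y)\to\cO_Y$ with $1\mapsto1$.

If $Y=X$, the same argument applies with $\pi$ the identity and with $E$ omitted.
\end{proof}

\begin{corollary}\label{cor:Vanishing}
Let $X$ be a projective embedding of $G/H$, let $Y\subseteq X$ be a $G$-orbit closure, and let $\cL$ be a nef line bundle on $X$. Then $H^i(Y,\cL)=0$ for $i>0$, and the restriction $H^0(X,\cL)\to H^0(Y,\cL)$ is surjective.
\end{corollary}

\begin{proof}
The vanishing follows from Theorem~\ref{thm:FRegular} and Fact~\ref{fact:Smith}. By \eqref{eq:DSplit} the sheaf $\cI_Y\otimes\cL$ is a direct summand of $F^e_*(\cI_Y\otimes\cL')$, where $\cL'=\cL^q(D)$ is ample. For a compatibly split subvariety $Y$ and an ample line bundle $\cL'$ one has $H^1(X,\cI_Y\otimes\cL')=0$ (see \cite[Theorem 1.2.8]{BK05}). Hence $H^1(X,\cI_Y\otimes\cL)=0$, which gives the surjectivity.
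\end{proof}

This completes the proof of Theorem~\ref{intro:A}.

\section{Application to the local structure of embeddings}\label{sec:Local}

The existence of the splitting determines the order of vanishing of $\tau_{\xi_0}$ along the $G$-stable divisors. This allows us to carry out the slice construction of \cite{BLV86} in odd characteristic.

\begin{theorem}\label{thm:Local}
Let $X$ be an embedding of $G/H$ and let $X^\circ\subseteq X$ be the complement of the colours. There is a closed $T$-stable subvariety $M\subseteq X^\circ$ such that the action map
$$ U_P\times M\to X^\circ $$
is an isomorphism. The variety $M$ is normal and has a dense $T$-orbit.
\end{theorem}

\begin{proof}
The weight of $\xi_0$ is opposite to that of $\eta_0$. So the restriction of $\xi_0$ to $V$ is the coordinate along $\eta_0$ in the weight space decomposition. By Lemma~\ref{lem:Lowest} it is a $B$-eigenvector in $V^\vee$. Hence $\tau_{\xi_0}$ is a non-zero $B$-eigensection, and
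$$ \mathcal A=\{[v]\in\PP(V):\langle v,\xi_0\rangle\neq0\} $$
is $B$-stable. The set $\mathcal A$ is a vector space with origin $[\eta_0]$, on which $T$ acts linearly and $\gamma$ acts with positive weights.

By Theorem~\ref{thm:Limit} the differential of the orbit map embeds $\fu_P$ into $\mathcal A$. Let $N\subseteq\mathcal A$ be a $T$-stable linear complement of the image. The action map
\begin{equation}\label{eq:Slice}
 U_P\times N\to\mathcal A
\end{equation}
is $\gamma$-equivariant, and its differential at the origin is bijective. Both coordinate rings are polynomial rings of the same dimension, graded by $\gamma$ with all generators in degrees of the same sign. By the graded Nakayama lemma, \eqref{eq:Slice} is an isomorphism.

Let $E$ be a $G$-stable prime divisor of $X$. By (K3) the kernel $\tau_{\xi_0}K_\Psi$ of the splitting in Theorem~\ref{thm:Split} vanishes to order at most $q-1$ along $E$. By Lemma~\ref{lem:Vanishing} its two factors vanish to order at least $1$ and $q-2$. So $\tau_{\xi_0}$ vanishes to order exactly one along $E$. The remaining components of the divisor of $\tau_{\xi_0}$ are colours. Since every $\tau_\xi$ vanishes along the $G$-stable divisors and $X$ is normal, all quotients $\tau_\xi/\tau_{\xi_0}$ are regular on $X^\circ$.

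By \eqref{eq:Tau} this means that $gH\mapsto[g\eta]$ extends to a $B$-equivariant morphism $\mu:X^\circ\to\mathcal A$. Let $M=\mu^{-1}(N)$ be the scheme-theoretic preimage. Pulling back \eqref{eq:Slice} gives $U_P\times M\simeq X^\circ$. In particular, $M$ is reduced, irreducible and normal. As $\tau_{\xi_0}\neq0$, the group $S\subseteq U_PT$ has a dense orbit in $X$. So $T$ has a dense orbit in $M$.
\end{proof}

\section{Canonical splittings}\label{sec:Canonical}

We now prove Theorem~\ref{intro:B}. Throughout this section we assume in addition that $G$ has no factor of type $G_2$ if $p=3$, so that all $d_\beta$ are non-zero in $k$.

\subsection{Canonical kernels}

For a simple root $\alpha$ let $x_\alpha:k\to U$ be the root homomorphism with derivative $e_\alpha$. A kernel $K\in H^0(X,\omega_X^{1-p})$ on a normal $G$-variety $X$ is \textit{$B$-canonical} if it is $T$-invariant and if $s\mapsto x_\alpha(s)K$ is a polynomial of degree at most $p-1$ for every simple $\alpha$. A Frobenius splitting is called $B$-canonical if its kernel is.

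In the following statement and in Lemma~\ref{lem:Unique} we may replace $G$ by the simply connected cover of its derived group. We write $\rho$ for the half sum of the positive roots, and $\St$ for the Steinberg module. It is the Weyl module of highest weight $(p-1)\rho$, and it is simple and self-dual.

\begin{fact}[{see \cite{Mat90} and \cite[Sections 4.1 and 4.2]{BK05}}]\label{fact:Canonical}\leavevmode
\begin{enumerate}
\item The $B$-canonical kernels are the images of a fixed lowest weight vector under the $B$-module maps $\St\otimes k_{(p-1)\rho}\to H^0(X,\omega_X^{1-p})$.
\item Every flag variety of $G$ with reduced stabilizer has a $B$-canonical splitting.
\item If $X$ has a $B$-canonical splitting, then $H^0(X,\cL)$ has a good filtration for every $G$-linearized line bundle $\cL$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:Unique}
If $K$ is a non-zero $B$-canonical kernel on $G/P^-$, then $\varphi_K(1)\neq0$.
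\end{lemma}

\begin{proof}
By Fact~\ref{fact:Canonical}~(2) it suffices to show that the $B$-canonical kernels form a space of dimension at most one. The module $W=H^0(G/P^-,\omega^{1-p})$ is induced from the character $\lambda=(p-1)\chi$ of $P^-$. The universal property of Weyl modules and Frobenius reciprocity give
$$ \Hom_B(\St\otimes k_{(p-1)\rho},W)\simeq\Hom_G(\St\otimes\St,W)\simeq\Hom_{P^-}(\St\otimes\St,k_\lambda). $$
Let $\St'\subseteq\St$ be the sum of the weight spaces whose weights differ from $(p-1)\rho$ by a sum of roots of $L$. This is a simple $L$-module (see \cite[II.2.11]{Jan03}). The difference $2(p-1)\rho-\lambda$ is a sum of roots of $L$. So the $\lambda$-weight space of $\St\otimes\St$ is contained in $\St'\otimes\St'$. Hence the last space above embeds into $\Hom_L(\St'\otimes\St',k_\lambda)$, which has dimension at most one by Schur's lemma.
\end{proof}

\subsection{The $r$-matrix}

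Put
$$ \mathbf r=\sum_{\beta>0}d_\beta\,e_\beta\wedge f_\beta\in{\textstyle\bigwedge^2}\fg. $$
The element $R$ from the introduction is the sum of the divided powers of $\mathbf r$. For $\theta\in\bigwedge\ft$ let $\xi(\theta)$ be the component of degree $n$ of $R\wedge\theta$. It is clearly $T$-invariant.

In characteristic zero the derived algebra has an invariant symmetric form with $(e_\beta,f_\beta)=d_\beta^{-1}$. The identities which we derive from this form have integral coefficients. They therefore hold for the split group over $\ZZ$, and hence over $k$.

\begin{lemma}\label{lem:Linear}
For every simple root $\alpha$ and every $\theta\in\bigwedge\ft$, the map $s\mapsto x_\alpha(s)\xi(\theta)$ is a polynomial of degree at most one.
\end{lemma}

\begin{proof}
The vectors $e_\beta$ with $\beta>0$, $\beta\neq\alpha$, span a module over the subgroup of rank one attached to $\alpha$, and the vectors $d_\beta f_\beta$ are the dual basis of the dual module. So $\mathbf r-d_\alpha e_\alpha\wedge f_\alpha$ is fixed by $x_\alpha(s)$. Since $x_\alpha(s)f_\alpha=f_\alpha+sh_\alpha-s^2e_\alpha$, we obtain
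$$ x_\alpha(s)\mathbf r=\mathbf r+s\,d_\alpha e_\alpha\wedge h_\alpha \qquad\mbox{and}\qquad x_\alpha(s)R=R\wedge(1+s\,d_\alpha e_\alpha\wedge h_\alpha). $$
For $y\in\ft$ we have $x_\alpha(s)y=y-s\,\alpha(y)e_\alpha$. Hence $x_\alpha(s)\theta=\theta+s\,e_\alpha\wedge\theta'$ for some $\theta'\in\bigwedge\ft$. In the product of the two expressions the term with $s^2$ contains $e_\alpha\wedge e_\alpha$, so it vanishes.
\end{proof}

\begin{proposition}\label{prop:NonZero}
There is $\theta\in\bigwedge\ft$ with $\overline\tau_{\xi(\theta)}\neq0$.
\end{proposition}

\begin{proof}
We have to find $g\in G$ and $\theta$ such that $\xi(\theta)$ restricts to a non-zero volume form on the $n$-dimensional space $W=(\Ad(g)\fh_0)^\perp\subseteq\fg^\vee$.

\textbf{Step 1.} We choose $g$. The Borel subgroups which are $P^-$-conjugate to $B$ form an open subset of $G/B$. For such a subgroup $B'$, the image of $B'\cap P^-$ in the Levi quotient $L$ of $P^-$ is a Borel subgroup $B'_L$ of $L$. The map $B'\mapsto B'_L$ is a surjective morphism to the flag variety of $L$. So the pairs $(B_1,B_2)$ for which $B_{1,L}$ and $B_{2,L}$ are defined and opposite form a non-empty open subset of $G/B\times G/B$. This subset meets the open $G$-orbit. We can therefore choose $g$ such that
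$$ B_1=g^{-1}Bg \qquad\mbox{and}\qquad B_2=g^{-1}B^-g $$
form such a pair. Put $\fn_1=\Ad(g^{-1})\fn$ and $\fn_2=\Ad(g^{-1})\fn^-$. We have $\fn\cap\fp^-=\fn\cap\fl$, and each $B_i$ is $P^-$-conjugate to $B$. So the projection $\fp^-\to\fl$ maps $\fn_i\cap\fp^-$ isomorphically onto the Lie algebra of the unipotent radical of $B_{i,L}$.

\textbf{Step 2.} We use the Casimir tensor. A subscript ``ad'' denotes the Lie algebra of the image of a subgroup in the adjoint group, and we identify the root spaces of $\fg$ and $\fg_{\rm ad}$. Let $\varpi_\alpha^\vee\in\ft_{\rm ad}$ be the fundamental coweights. The tensor
$$ \sum_{\beta>0}d_\beta(e_\beta\otimes f_\beta+f_\beta\otimes e_\beta)+\sum_{\alpha\ \rm simple}d_\alpha\,h_\alpha\otimes\varpi_\alpha^\vee\in\fg\otimes\fg_{\rm ad} $$
is $G$-invariant, so it defines an equivariant map $\kappa:\fg^\vee\to\fg_{\rm ad}$. By \eqref{eq:Transversal} the non-zero weights of $\fh_0^\perp$ are the roots of the unipotent radical of $P^-$. Hence $\kappa(\fh_0^\perp)\subseteq\fp^-_{\rm ad}$, and the image of $\kappa(\fh_0^\perp)$ in $\fl_{\rm ad}$ lies in $\ft_{\rm ad}$. This image is $L$-stable, because $\fh_0$ is $P^-$-stable. So it lies in every $L$-conjugate of $\ft_{\rm ad}$.

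\textbf{Step 3.} Let $W_0$ be the radical of the alternating form $\mathbf r|_W$. We show that an element $w\in W_0$ which vanishes on $\ft$ is zero. Put
$$ a=\sum_{\beta>0}d_\beta\,w(f_\beta)e_\beta\in\fn, \qquad b=\sum_{\beta>0}d_\beta\,w(e_\beta)f_\beta\in\fn^-. $$
The contraction of $\mathbf r$ with $w$ is $b-a$. It lies in $\Ad(g)\fh_0\subseteq\Ad(g)\fp^-$, because $w\in W_0$. Since $w$ vanishes on $\ft$, we also have
$$ a+b=\kappa(w)\in\Ad(g)\kappa(\fh_0^\perp). $$
As $p\neq2$, both $a_1=\Ad(g^{-1})a\in\fn_1$ and $a_2=\Ad(g^{-1})b\in\fn_2$ lie in $\fp^-_{\rm ad}$. By Step 1 their images in $\fl_{\rm ad}$ lie in the two nilpotent summands of a triangular decomposition. By Step 2 the sum of these images lies in the toral summand. So both images vanish, and $a_1=a_2=0$ by Step 1. Since all $d_\beta$ are non-zero, $w=0$.

\textbf{Step 4.} By Step 3 there are $y_1,\ldots,y_j\in\ft$ which restrict to a basis of $W_0^\vee$. Put $\theta=y_1\wedge\cdots\wedge y_j$. The form $\mathbf r$ is non-degenerate on $W/W_0$, so its divided power of order $(n-j)/2$ is a non-zero volume form on $W/W_0$. The product of this form with $\theta$ is a non-zero volume form on $W$, and it is the restriction of $\xi(\theta)$.
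\end{proof}

\subsection{Good filtrations}

\begin{theorem}\label{thm:Canonical}
There is $\theta\in\bigwedge\ft$ such that $\tau_{\xi(\theta)}^{\,p-1}$ is the kernel of a $B$-canonical splitting of every embedding $X$ of $G/H$. This splitting is compatible with all closed $G$-stable subvarieties of $X$.
\end{theorem}

\begin{proof}
Take $\theta$ from Proposition~\ref{prop:NonZero} and let $\Phi=\xi(\theta)^{p-1}$, the power being taken in the symmetric algebra. The maps $\Phi\mapsto K_\Phi$ and $\Phi\mapsto\overline K_\Phi$ are $G$-equivariant. So both kernels are $B$-canonical by Lemma~\ref{lem:Linear}. Since $\overline K_\Phi\neq0$, Theorem~\ref{thm:Trace} and Lemma~\ref{lem:Unique} give
$$ \varphi_\Phi(1)=\overline\varphi_\Phi(1)\neq0. $$
After rescaling $\theta$ this constant is $1$. The compatibility is Lemma~\ref{lem:Vanishing}~(3).
\end{proof}

\begin{corollary}\label{cor:Good}
For every $G$-linearized line bundle $\cL$ on an embedding $X$ of $G/H$, the module $H^0(X,\cL)$ has a good filtration in which each dual Weyl module occurs at most once.
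\end{corollary}

\begin{proof}
The filtration exists by Theorem~\ref{thm:Canonical} and Fact~\ref{fact:Canonical}~(3). In a module with a good filtration, the multiplicity of the dual Weyl module of highest weight $\lambda$ is the dimension of the space of $B$-eigenvectors of weight $\lambda$ (see \cite[II.4.16]{Jan03}). This dimension is at most one, since $B$ has a dense orbit in $X$.
\end{proof}

\begin{example}
Let $G=\SL_2$, let $H$ be a maximal torus, and let $X=\PP^1\times\PP^1$. Here one can take $\theta=1$, so that $\xi=e\wedge f$. In affine coordinates $\tau_\xi=\pm(x^2-y^2)\,\partial_x\wedge\partial_y$. The coefficient of $(xy)^{p-1}$ in $(x^2-y^2)^{p-1}$ is $\pm\binom{p-1}{(p-1)/2}$. It is non-zero for every odd $p$, as Theorem~\ref{thm:Canonical} predicts.
\end{example}

\section{Two examples: the role of the hypotheses}\label{sec:Examples}

In this section $p$ is arbitrary. We prove Theorem~\ref{intro:C}.

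\subsection{An inseparable Borel orbit}\label{sec:Inseparable}

Fix a power $q\geq4$ of $p$. For a matrix or a vector $g$, let $g^{(q)}$ be obtained by raising all entries to the $q$-th power. Let $M_3$ be the space of $3\times3$ matrices and consider
$$ X=\big\{([a],[v],[w])\in\PP(M_3)\times\PP^2\times\PP^2:av^{(q)}\in kw\big\}. $$
The group $G=\GL_3\times\GL_3$ acts on $X$ by
$$ (g_1,g_2)\cdot([a],[v],[w])=\big([g_1a(g_2^{(q)})^{-1}],[g_2v],[g_1w]\big). $$
Let $\cL$ be the restriction of $\cO(1,1,1)$ to $X$. It is very ample and $G$-linearized.

\begin{proposition}\label{prop:Inseparable}
The variety $X$ is a smooth projective embedding of $G/H$ for a connected reduced spherical subgroup $H$, and
$$ \dim H^1(X,\cL)=3\binom{q-2}{2}>0. $$
In particular, $X$ is not Frobenius split. The cone $\Spec\bigoplus_{m\geq0}H^0(X,\cL^m)$ is an embedding of a spherical homogeneous space of $G\times\Gm$ with reduced stabilizer, and it is not Cohen--Macaulay.
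\end{proposition}

\begin{proof}
Let $\cQ$ be the tautological quotient bundle of rank two on $\PP^2$. The assignment $a\mapsto av^{(q)}\bmod kw$ defines an exact sequence of vector bundles
$$ 0\to\cE\to M_3\otimes\cO\to\cO(q)\boxtimes\cQ\to0 $$
on $\PP^2\times\PP^2$, and $X$ is the bundle of lines in $\cE$. So $X$ is smooth, irreducible and projective of dimension $10$.

On the open subset $\det a\neq0$ we have $[w]=[av^{(q)}]$, so this subset is isomorphic to $\PGL_3\times\PP^2$. It is a single $G$-orbit. The Lie algebra of the first factor of $G$ spans the tangent directions of $\PGL_3$, and that of the second factor spans those of $\PP^2$. Hence the orbit map is separable, and the orbit is $G/H$ for the connected reduced subgroup
$$ H=\{(zg^{(q)},g):z\in k^\times,\ g\in Q\}, $$
where $Q\subseteq\GL_3$ is the stabilizer of a line.

Let $B$ be the product of the lower and the upper triangular group. It has an open orbit through $1\in\PGL_3$. The stabilizer of this point contains $(t^{(q)},t)$ for all diagonal $t$, and this torus has an open orbit in $\PP^2$. So $H$ is spherical.

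The direct image of $\cL$ on $\PP^2\times\PP^2$ is $\cE^\vee(1,1)$, and the higher direct images vanish. Dualizing the sequence above and using $\cQ^\vee(1)\simeq\cQ$, we obtain
$$ 0\to\cO(1-q)\boxtimes\cQ\to\cO(1,1)^{\oplus9}\to\cE^\vee(1,1)\to0. $$
The middle term has no higher cohomology, and neither has $\cQ$. Therefore
$$ H^1(X,\cL)\simeq H^2(\PP^2,\cO(1-q))\otimes H^0(\PP^2,\cQ), $$
which has the stated dimension. Ample line bundles on a split projective variety have no higher cohomology (see \cite[Theorem 1.2.8]{BK05}), so $X$ is not split.

The cone is normal of dimension $11$. Its open $(G\times\Gm)$-orbit is a $\Gm$-torsor over $G/H$, so this orbit is spherical and its orbit map is separable. The second local cohomology group of the cone at its vertex is $\bigoplus_{m\in\ZZ}H^1(X,\cL^m)\neq0$. Hence the cone is not Cohen--Macaulay.
\end{proof}

\subsection{Characteristic two}

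\begin{proposition}\label{prop:Two}
Let $p=2$ and $G=(\PGL_2)^3$. The second symmetric power $X$ of $(\PP^1)^3$ is an embedding of $G/H$ for a separably spherical pair $(G,H)$, and it is not Cohen--Macaulay.
\end{proposition}

\begin{proof}
The variety $X$ is the quotient of $(\PP^1\times\PP^1)^3$ by the involution which exchanges the two coordinates in all three factors. So it is normal and projective. The Borel subgroup of $\PGL_2$ fixing $\infty$ acts on $\PP^1\times\PP^1$ with the vector fields $\partial_x+\partial_y$ and $x\partial_x+y\partial_y$. They are linearly independent at the points of $\Aff^2$ with $x\neq y$. The quotient map is \'etale where the involution acts freely. So a Borel subgroup of $G$ has an open orbit in $X$ with smooth orbit map, which proves the first claim.

An open subset of $X$ is the quotient of $W=k^3\oplus k^3$ by the group $\Gamma=\ZZ/2\ZZ$ exchanging the summands. By Ellingsrud--Skjelbred~\cite{ES80}, the invariant ring of a linear action of a group $\Gamma$ of order $p$ on $W$ has depth $\min\{\dim W^\Gamma+2,\dim W\}$ at the origin. Here this depth is $5$, while the dimension is $6$.
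\end{proof}

\end{document}
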